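\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\,dx}
\newcommand{\Lapm}{\Delta_m}
\newcommand{\Am}{\mathcal A}
\newcommand{\DD}{\mathcal D}

\title{The $m$-Laplace equation with a general nonlinearity:\\
radial symmetry and the Liouville property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $1<m<n$ and let $f$ be continuous and nonnegative. We study positive
solutions of
\[
 -\Delta_m u=f(u)\quad\text{in }\mathbb R^n
\]
with no monotonicity, homogeneity or subcriticality condition on $f$, and no
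decay or energy condition on $u$. If $n\leqslant m+1$, every bounded solution is
radial. If $n\leqslant 2m$ and $f$ is positive, a bounded positive solution
exists if and only if a positive radial solution exists. Both ranges are
optimal; for the Laplacian they are $n\leqslant3$ and $n\leqslant4$. In every
dimension $n>m+1$, a bounded nonradial solution with infimum zero can exist only
if $\int_0^sf=o(s^{m(n-2)/(n-1-m)})$, and this exponent is sharp. The main tool
is a flux inequality for the minimum of $u$ over segments that are symmetric
about a hyperplane.

\medskip
\noindent\textbf{Keywords:} $m$-Laplace equation, radial symmetry,
Liouville-type theorem

\noindent\textbf{2020 Mathematics Subject Classification:}
Primary 35B53; Secondary 35B06, 35J92.
\end{abstract}

\section{Introduction}

In 1981, Gidas and Spruck~\cite{GS} proved that $-\Delta u=u^p$ has no positive
solution in $\R^n$ when $1<p<\frac{n+2}{n-2}$. For $p>1$, this is exactly the
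range in which there is no positive radial solution. At the endpoint,
Caffarelli, Gidas and Spruck~\cite{CGS} showed that all positive solutions are
radial. The corresponding theorems for the $m$-Laplacian are due to Serrin and
Zou~\cite{SZ2002} and to Zhang~\cite{Zhang}. Recently, Wu, Yan and
Zhu~\cite{WYZ1,WYZ2} obtained both results for $-\Lapm u=u^p|Du|^q$. Their
critical curve is again the threshold for radial solutions, which was found for
$m=2$ by Bidaut-V\'eron, Garc\'ia-Huidobro and V\'eron~\cite{BGHV}. The
Lane--Emden conjecture, proved in~\cite{OpenAI}, is a statement of the same kind
for a system.

In each of these problems an ordinary differential equation predicts the
answer, but the proof relies on the particular form of the nonlinearity. It is
natural to ask whether a general principle lies behind them. We study this for
\begin{equation}\label{eq}
 -\Lapm u=f(u)\qquad\text{in }\R^n,\qquad 1<m<n,
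\end{equation}
where $\Lapm u=\operatorname{div}(|Du|^{m-2}Du)$. There are two questions. Is
every bounded positive solution radial? If there is no positive radial solution,
does it follow that there is no bounded positive solution? The latter conclusion
is called the Liouville property. It is the hypothesis from which universal
singularity and decay estimates are derived; see~\cite{PQS,QS}.

The known Liouville theorems impose a structural condition on $f$. For $m=2$,
Li and Zhang~\cite{LZ} assumed that $s^{-(n+2)/(n-2)}f(s)$ is nonincreasing, and
\cite{Zhang} uses the analogous assumption for general $m$. Integral conditions
were introduced by Quittner and Souplet~\cite{QS}; see also~\cite{Dich}.
Under a strict Pohozaev inequality, \cite{QS} also treats power-like
nonlinearities, and gradient systems, when $n\leqslant4$ or
$p<\frac{n-1}{n-3}$. These conditions are sufficient ones. Already for
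$f(s)=s^p+s^q$ with $p<\frac{n+2}{n-2}<q$, the existence of radial solutions
depends on $p$ and $q$ in a delicate way~\cite{LinNi,BFP}.

The known symmetry theorems for general $f$ need information at infinity. The
method of moving planes requires that $u$ tend to zero, together with a rate of
decay or a monotonicity condition on $f$ near zero; see Gidas, Ni and
Nirenberg~\cite{GNN}, Li and Ni~\cite{LiNi}, Zou~\cite{Zou}, and Serrin and
Zou~\cite{SZ1999}. The continuous Steiner symmetrization of Brock~\cite{Brock}
allows rough nonlinearities, and applies to decaying solutions of finite energy.

Throughout, $f$ is continuous on $[0,\infty)$, $F(s)=\int_0^sf$, and a solution
is a weak solution in $W^{1,m}_{\rm loc}\cap L^\infty_{\rm loc}$. If
$f\geqslant0$ and $u$ is a nonconstant positive solution, then $u-\inf u$ is a
positive solution of an equation of the same form. So the normalization
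$\inf u=0$ below is no restriction.

\begin{theorem}\label{thm:sym}
Assume $1<m<n$ and $f\geqslant0$. Let $u$ be a positive solution of \eqref{eq}
with $\inf u=0$. Then $u$ is radially symmetric and nonincreasing about some
point in each of the following cases:
\begin{enumerate}
\item[\rm(i)] $n<m+1$;
\item[\rm(ii)] $n=m+1$ and $u$ is bounded;
\item[\rm(iii)] $n>m+1$, $u$ is bounded, and
\[
 \limsup_{s\downarrow0}\frac{F(s)}{s^\beta}>0,\qquad
 \beta=\frac{m(n-2)}{n-1-m};
\]
\item[\rm(iv)] $\displaystyle
 \liminf_{R\to\infty}R^{\,n-1-m}
 \Bigl(\sup_{B_{2R}\setminus B_R}u\Bigr)\Bigl(\inf_{B_R}u\Bigr)^{m-1}=0$.
\end{enumerate}
\end{theorem}

Thus every bounded solution of $-\Delta u=f(u)$ in $\R^3$ is radial, whatever
the continuous function $f\geqslant0$. For $n\geqslant4$, the same holds for
bounded positive solutions if $f>0$ on $(0,\infty)$ and
$f(s)\geqslant cs^{(n-1)/(n-3)}$ near zero. For example, the radial theory of
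\cite{BFP} describes all bounded positive solutions of $-\Delta u=u^p+u^q$ when
$p\leqslant\frac{n-1}{n-3}$, however large $q$ is. The product in (iv) is the
one in the Schoen-type Harnack inequality of~\cite{Zhang}, which bounds it by
$CR^{m-n}$ for the critical equation. By (iv), every nonradial solution obeys the
reverse inequality, with $n-1$ in place of $n$. The dimension $m+1$ and the
exponents in (iii) and (iv) are optimal; see Section~\ref{sec:examples}.

The second question has a positive answer in a larger range of dimensions.

\begin{theorem}\label{thm:liouville}
Assume $1<m<n$.
\begin{enumerate}
\item[\rm(i)] Let $n\leqslant2m$ and $f>0$ on $(0,\infty)$. Then \eqref{eq} has
a bounded positive solution if and only if it has a positive radial solution.
\item[\rm(ii)] Let $n>2m$. There is a nondecreasing $f$, positive and locally
Lipschitz on $(0,\infty)$, such that \eqref{eq} has a bounded positive solution
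and no positive radial solution.
\end{enumerate}
\end{theorem}

For the Laplacian, the Liouville property is therefore decided by the radial
equation for every positive $f$ exactly when $n\leqslant4$. The method also
applies to nonlinearities that change sign.

\begin{corollary}\label{cor:ground}
Let $f$ be locally Lipschitz on $[0,\infty)$, and let $u>0$ solve
$-\Delta u=f(u)$ in $\R^3$ with $u(x)\to0$ as $|x|\to\infty$. If $f\geqslant0$
near zero, or if $f$ is real analytic, then $u$ is radially symmetric.
\end{corollary}

We do not know whether boundedness can be dropped in
Theorem~\ref{thm:sym}(ii), (iii) or in Theorem~\ref{thm:liouville}(i). We do not
treat gradient terms, and Theorem~\ref{thm:sym} does not extend to arbitrary
ones. Indeed, $u=(1+x_1^2+x_2^2+\frac12x_3^2)^{-1/4}$ satisfies
$-\Delta u=\frac54u^5-5|Du|^2/u>0$ in $\R^3$.

\medskip
\textbf{Exponents and notation:} We write
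\[
 m^*=\frac{nm}{n-m},\qquad \kappa=\frac{n-m}{m-1},\qquad
 \kappa_1=\frac{n-1-m}{m-1}.
\]
The last two are the decay exponents of the fundamental solutions in $\R^n$ and
$\R^{n-1}$. For $n>m+1$,
\begin{equation}\label{exponents}
 \beta=m+\frac m{\kappa_1}=1+\frac{n-1}{\kappa_1},\qquad
 \beta\geqslant m^*\iff n\leqslant2m.
\end{equation}
Set $L(\xi)=|\xi|^m/m$, $\Am(\xi)=|\xi|^{m-2}\xi$, and
\[
 \DD(\xi,\zeta)=L(\xi)-L(\zeta)-\Am(\zeta)\cdot(\xi-\zeta).
\]
The function $\DD$ is continuous and nonnegative, and it vanishes only when
$\xi=\zeta$.

\medskip
\textbf{The structure of the proof:} Given a hyperplane $\{z=0\}$, we consider
\[
 w(x',z)=\min_{|t|\leqslant z}u(x',t).
\]
This is a supersolution, it is monotone in $z$, and it has the same normal
stress as $u$ on the hyperplane. Hence its failure to be a solution is bounded
by the energy of $u$ on a distant surface. When that energy can be made small,
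the gradients at the two ends of a chord of a level set are mirror images. This
reflection property is Brock's local symmetry~\cite{Brock}, and he showed that
it forces level sets to be spheres. The function $w$ replaces his
symmetrization, so that neither decay nor finite energy is needed. A related
pairing of the endpoints of intervals is used in the pressure estimate
of~\cite{OpenAI}.

Section~\ref{sec:local} collects local estimates, and Section~\ref{sec:flux}
proves the symmetry criterion. The distant surfaces are constructed in
Section~\ref{sec:sym}. Spheres suffice except in the borderline case of (iii),
which is the case needed for $n=2m$. Section~\ref{sec:liouville} shows that a
radial solution exists whenever $F(s)=o(s^{m^*})$, and constructs the examples.

\section{Local estimates and lower envelopes}\label{sec:local}

\subsection{Interior regularity and superharmonic functions}

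We use three classical facts. First, a locally bounded weak solution of
$-\Lapm v=g$ with $g\in L^\infty_{\rm loc}$ belongs to
$C^{1,\alpha}_{\rm loc}$, with estimates depending on local bounds for $v$ and
$g$ \cite{DiB,Tolksdorf}. In particular, solutions of \eqref{eq} are $C^1$, and
bounded solutions have bounded gradient. Second, if $v\geqslant0$ is
$m$-superharmonic in $B_{8r}$ and $0<\sigma<\frac{n(m-1)}{n-m}$, then
\begin{equation}\label{weakH}
 \Bigl(r^{-n}\int_{B_{4r}}v^\sigma\dd\Bigr)^{1/\sigma}
 \leqslant C\inf_{B_{2r}}v.
\end{equation}
Third, if $v\geqslant0$ is $m$-subharmonic in $B_{2r}$, then
\begin{equation}\label{localmax}
 \sup_{B_r}v^m\leqslant Cr^{-n}\int_{B_{2r}}v^m\dd.
\end{equation}
For the last two see \cite{Trudinger,HKM}. The next lemma is standard; its first
two bounds are also used in \cite[Section~2]{WYZ2}.

\begin{lemma}\label{lem:super}
Let $u>0$ be $C^1$ with $-\Lapm u=\mu\geqslant0$ in $B_{8r}$, and let
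$\ell=\inf_{B_r}u$. For every $k>0$,
\begin{gather*}
 \int_{B_{2r}}|Du|^{m-1}\dd\leqslant Cr^{n-m+1}\ell^{m-1},\qquad
 \mu(B_r)\leqslant Cr^{n-m}\ell^{m-1},\\
 \int_{B_r\cap\{u<k\}}|Du|^m\dd\leqslant Ck\,r^{n-m}\ell^{m-1},
\end{gather*}
where $C=C(n,m)$.
\end{lemma}

\begin{proof}
Fix a small $t>0$. Testing with $u^{-t}$ times the $m$-th power of a cutoff gives
\[
 \int_{B_{2r}}u^{-1-t}|Du|^m\dd\leqslant Cr^{-m}\int_{B_{4r}}u^{m-1-t}\dd.
\]
The first bound follows from H\"older's inequality and from \eqref{weakH} with
$\sigma=m-1-t$ and $\sigma=(1+t)(m-1)$. For the other two, test with $\zeta$ and
with $(k-u)_+\zeta$, where $\zeta$ is a cutoff between $B_r$ and $B_{2r}$.
\end{proof}

\subsection{Lower envelopes}

\begin{lemma}\label{lem:min}
Let $\Lambda$ be a compact metric space, and let $u_\lambda$,
$\lambda\in\Lambda$, be positive solutions of $-\Lapm u_\lambda=f(u_\lambda)$ in
an open set. Assume that $u_\lambda(x)$ and $Du_\lambda(x)$ are continuous in
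$(\lambda,x)$. Then $w=\min_\lambda u_\lambda$ is locally Lipschitz and
$-\Lapm w\geqslant f(w)$ weakly. If $w$ is differentiable at $x$, then
$Dw(x)=Du_\lambda(x)$ for every $\lambda$ with $u_\lambda(x)=w(x)$.
\end{lemma}

\begin{proof}
The family is locally uniformly Lipschitz. The last assertion holds because
$u_\lambda-w$ has a minimum at $x$.

Let $v_1,v_2$ be locally Lipschitz supersolutions, let $\varphi\geqslant0$ be a
test function, and put $\theta=\min\{1,(v_2-v_1)_+/\varepsilon\}$. Test the two
inequalities with $\theta\varphi$ and $(1-\theta)\varphi$ and add. Since
$(\Am(Dv_1)-\Am(Dv_2))\cdot D\theta\leqslant0$, we obtain
\[
 \int\bigl(\theta\Am(Dv_1)+(1-\theta)\Am(Dv_2)\bigr)\cdot D\varphi\dd
 \geqslant\int\bigl(\theta f(v_1)+(1-\theta)f(v_2)\bigr)\varphi\dd.
\]
Letting $\varepsilon\downarrow0$ shows that $\min\{v_1,v_2\}$ is a supersolution.

Now let $w_k$ be the minimum over the first $k$ terms of a dense sequence in
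$\Lambda$. Then $w_k\to w$ locally uniformly. For almost every $x$ there are
$\lambda_k$ with $w_k(x)=u_{\lambda_k}(x)$ and $Dw_k(x)=Du_{\lambda_k}(x)$. Every
cluster point of $(\lambda_k)$ is minimizing at $x$. Hence $Dw_k\to Dw$ almost
everywhere and locally boundedly, and the inequality passes to the limit.
\end{proof}

When $F(s)>0$, we attach to the level $s$ the length
\[
 \tau(s)=sF(s)^{-1/m}.
\]

\begin{lemma}\label{lem:radial}
Let $f\geqslant0$, let $u$ be a positive solution of \eqref{eq}, and let
$v(r)=\min_{\overline{B_r(y)}}u$. Then $\Phi=r^{n-1}|v'|^{m-1}$ has a
nondecreasing representative, and for $0<r_1<r_2$,
\begin{equation}\label{radial}
 r|v'|\leqslant\kappa v,\qquad
 F(v(r_1))-F(v(r_2))\leqslant\bigl(r_1^{1-n}\Phi(r_2)\bigr)^{m/(m-1)}.
\end{equation}
If $f>0$ on $(0,\infty)$, then $\inf u=0$. If $\inf u=0$ and $F(s)>0$, then
\begin{equation}\label{inradius}
 \inf_{B_{C_1\tau(s)}(y)}u\leqslant s\qquad\text{for every }y\in\R^n,
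\end{equation}
with $C_1=C_1(n,m)$.
\end{lemma}

\begin{proof}
By the minimum principle, $v(|x|)=\min_{O\in O(n)}u(y+Ox)$. Lemma~\ref{lem:min}
gives $\Phi'\geqslant r^{n-1}f(v)$ in distributions. Therefore
\[
 v(r)\geqslant\int_r^\infty\bigl(\Phi(r)t^{1-n}\bigr)^{1/(m-1)}dt
 =\kappa^{-1}r|v'(r)|.
\]
On $(r_1,r_2)$ we have $|v'|^{m-1}\leqslant r_1^{1-n}\Phi(r_2)$ and
$\int_{r_1}^{r_2}f(v)\,dr\leqslant r_1^{1-n}\Phi(r_2)$. This proves
\eqref{radial}. If $f>0$ on $(0,\infty)$ and $\inf u>0$, then
$\Phi\geqslant cr^n$, so $v\to-\infty$, which is absurd.

By \eqref{radial}, $F(v(r))-F(v(2r))\leqslant Cr^{-m}v(r)^m$. If $v\to0$,
summation over dyadic radii gives $F(v(r))\leqslant C_1^mr^{-m}v(r)^m$. If
$u(y)>s$, apply this at a radius where $v(r)=s$ to obtain \eqref{inradius}.
Otherwise \eqref{inradius} is trivial.
\end{proof}

\subsection{A lower bound for the mass}

The next lemma is needed only for Theorem~\ref{thm:sym}(iii).

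\begin{lemma}\label{lem:mass}
Let $f\geqslant0$ and let $u$ be a positive solution of \eqref{eq} with
$\inf u=0$. Let $0<s'<s$ satisfy $F(s')=\frac12F(s)>0$, and put $\tau=\tau(s)$.
If $u\geqslant s$ in $B_{\theta\tau}(y)$, then
\[
 \int_{B_{8C_1\tau}(y)\cap\{s'<u<s\}}f(u)\dd
 \geqslant c(n,m,\theta)\,s^{m-1}\tau^{n-m}.
\]
\end{lemma}

\begin{proof}
After replacing $u$ by $u(y+\tau x)/s$ and $f$ by
$\tau^ms^{1-m}f(s\,\cdot)$, we may assume $y=0$ and $s=\tau=F(s)=1$. Let $v$ be as
in Lemma~\ref{lem:radial}, and let $\rho$ be the first radius with $v(\rho)=s'$.
By \eqref{inradius}, $\theta<\rho\leqslant2C_1$. The second inequality in
\eqref{radial}, with $r_1=\theta$ and $r_2=\rho$, gives $\Phi(\rho)\geqslant c$.
Hence $v(2\rho)\leqslant s'-c$. Applying \eqref{localmax} to
$(s'-u)_+\leqslant1$, we find
\[
 |B_{4\rho}\cap\{u<s'\}|\geqslant c.
\]

Let $G(t)=\int_0^tf\,\mathbf 1_{(s',1)}$ and $E=B_{4\rho}\cap\{s'<u<1\}$. The
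function $G(u)$ equals $\frac12$ in $B_\theta$ and vanishes on $\{u<s'\}$. The
Poincar\'e inequality in $B_{4\rho}$ therefore yields
\[
 \int_Ef(u)|Du|\dd\geqslant c.
\]
Next, test the equation with $(\frac12-G(u))\zeta\geqslant0$, where $\zeta$ is a
cutoff between $B_{4\rho}$ and $B_{8\rho}$. By Lemma~\ref{lem:super},
\[
 \int_Ef(u)|Du|^m\dd\leqslant\frac C\rho\int_{B_{8\rho}}|Du|^{m-1}\dd\leqslant C.
\]
H\"older's inequality for the measure $f(u)\dd$ now gives
$\int_Ef(u)\dd\geqslant c$.
\end{proof}

\section{The flux inequality and the reflection property}\label{sec:flux}

In this section $u$ is a positive solution of \eqref{eq}, and $f$ may change
sign. Put $F_-(s)=\int_0^s\max\{-f,0\}$.

\subsection{The symmetric minimum and the flux inequality}

Fix a hyperplane $\Pi$ and orthogonal coordinates $x=(x',z)$ in which
$\Pi=\{z=0\}$. A \emph{cutoff for $\Pi$} is a compactly supported Lipschitz
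function $\chi:\R^n\to[0,1]$ that is even in $z$ and nonincreasing in $|z|$. We
consider the following condition.
\begin{itemize}
\item[(C)] For every hyperplane $\Pi$, every ball $B$ and every $\varepsilon>0$,
there is a cutoff $\chi$ for $\Pi$ such that $\chi=1$ on $B$ and
\[
 \int_{\R^n}\bigl(|Du|^m+F_-(u)\bigr)|D\chi|\dd<\varepsilon.
\]
\end{itemize}

On $\R^n_+=\{z>0\}$ define
\[
 w(x',z)=\min_{|t|\leqslant z}u(x',t).
\]
Then $0<w\leqslant u$, and $w$ is nonincreasing in $z$. On a strip
$\{T/2<z<T\}$, the function $w$ is the minimum of the solutions
$u(x',\pm(z-\sigma))$, $0\leqslant\sigma\leqslant T$. By Lemma~\ref{lem:min},
\[
 \nu=-\Lapm w-f(w)
\]
is a nonnegative Radon measure on $\R^n_+$. Moreover, for almost every $(x',z)$
and every minimizing $t\in[-z,z]$,
\begin{equation}\label{jet}
 (w,D'w,|w_z|)(x',z)=(u,D'u,|u_z|)(x',t).
\end{equation}
For a function $v$, write $v^h(x',z)=v(x',z-h)$.

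\begin{proposition}\label{prop:flux}
Let $K\subset\R^n_+$ be compact, and let $\chi$ be a cutoff for $\Pi$ with
$\chi=1$ on $K$. Then
\begin{equation}\label{flux}
\begin{split}
 &\limsup_{h\downarrow0}\frac1h\left[\int_K(w^h-w)\,d\nu
 +\int_K\DD(Dw^h,Dw)\dd\right]\\
 &\qquad\leqslant3\int_{\R^n}\bigl(|Du|^m+F_-(u)\bigr)|D\chi|\dd.
\end{split}
\end{equation}
Both integrands on the left are nonnegative.
\end{proposition}

\begin{proof}
For a locally Lipschitz function $v$, introduce the stress vector
\[
 J[v]=v_z\,\Am(Dv)-\bigl(L(Dv)-F(v)\bigr)e_n.
\]

\medskip
\noindent\textit{An identity for difference quotients.}
Suppose that $-\Lapm v=f(v)+\nu_v$ in $\R^n_+$ for a Radon measure $\nu_v$. Let
$\varphi\geqslant0$ be Lipschitz with compact support in $\R^n_+$. Test the
equation with $\varphi(v^h-v)$, and use
\[
 \Am(Dv)\cdot(Dv^h-Dv)=L(Dv^h)-L(Dv)-\DD(Dv^h,Dv).
\]
This gives
\begin{align*}
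 I_h[v]&:=\int\varphi(v^h-v)\,d\nu_v+\int\varphi\,\DD(Dv^h,Dv)\dd\\
 &=\int(\varphi^{-h}-\varphi)L(Dv)\dd
 +\int(v^h-v)\bigl(\Am(Dv)\cdot D\varphi-\varphi f(v)\bigr)\dd.
\end{align*}
Since $\int\varphi f(v)v_z\dd=-\int\varphi_zF(v)\dd$, dominated convergence yields
\[
 \lim_{h\to0}\frac{I_h[v]}h=-\int J[v]\cdot D\varphi\dd.
\]
For $v=u$ we have $\nu_v=0$. Then $I_h[u]\geqslant0$ for both signs of $h$, so
the limit is zero. Consequently,
\begin{equation}\label{difference}
 \lim_{h\downarrow0}\frac{I_h[w]}h=\int\bigl(J[u]-J[w]\bigr)\cdot D\varphi\dd.
\end{equation}

\medskip
\noindent\textit{The hyperplane contributes nothing.}
Take $\varphi=\chi\,\eta_\varepsilon(z)$, where $\eta_\varepsilon$ vanishes for
$z\leqslant\varepsilon$, equals one for $z\geqslant2\varepsilon$, and is linear in
between. For small $\varepsilon$ we have $\varphi=1$ on $K$. The component
\[
 J_n[v]=|Dv|^{m-2}v_z^2-L(Dv)+F(v)
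\]
is a continuous function of $(v,D'v,|v_z|)$. By \eqref{jet} and the continuity of
$Du$,
\[
 \frac1\varepsilon\int_{\{\varepsilon<z<2\varepsilon\}}
 \chi\bigl(J_n[u]-J_n[w]\bigr)\dd\longrightarrow0\qquad(\varepsilon\downarrow0).
\]
Hence the left side of \eqref{flux} is at most
$\int_{\R^n_+}(J[u]-J[w])\cdot D\chi\dd$.

\medskip
\noindent\textit{The remaining terms.}
Since $\chi_z\leqslant0$ in $\R^n_+$, the last integrand equals
\[
 u_z\Am(Du)\cdot D\chi-w_z\Am(Dw)\cdot D\chi
 +|\chi_z|\bigl(L(Du)-L(Dw)+F(w)-F(u)\bigr).
\]
Here $L(Dw)\geqslant0$, and $F(w)-F(u)\leqslant F_-(u)$ because
$0<w\leqslant u$. If $w_z\ne0$ in \eqref{jet}, then $t$ is not an interior
minimum point, so $t=\pm z$. Therefore
\[
 |w_z||Dw|^{m-1}\leqslant|Du|^m(x',z)+|Du|^m(x',-z)
\]
almost everywhere. As $\chi$ is even in $z$, \eqref{flux} follows.
\end{proof}

\subsection{Reflection of the gradient}

\begin{proposition}\label{prop:reflect}
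Assume {\rm(C)}. Let $x\ne y$ and $\omega=(y-x)/|y-x|$. Suppose that
$u(x)=u(y)$, that $u>u(x)$ on the open segment from $x$ to $y$, and that
$\omega\cdot Du(x)>0$. Then
\begin{equation}\label{reflect}
 Du(y)=Du(x)-2\bigl(\omega\cdot Du(x)\bigr)\omega.
\end{equation}
\end{proposition}

\begin{proof}
Choose coordinates with $x=(0,-z_0)$ and $y=(0,z_0)$, $z_0>0$. Put
\[
 u^\pm(x',z)=u(x',\pm z),\qquad
 w^\pm(x',z)=\min_{0\leqslant t\leqslant z}u^\pm(x',t),\qquad
 \alpha_\pm=-u^\pm_z(y).
\]
Then $w=\min\{w^+,w^-\}$, $w^+(y)=w^-(y)$, $\alpha_->0$, and
$\alpha_+\geqslant0$. Recall that $u^\pm(0,t)>u(y)$ for $0\leqslant t<z_0$. Hence
$w^\pm=u^\pm$ near $y$ whenever $\alpha_\pm>0$. In any case, on each vertical
line $w^\pm_z$ equals $0$ or $u^\pm_z$ almost everywhere. It follows that
$w_z^\pm$ is uniformly close to $-\alpha_\pm$ near $y$, also when $\alpha_+=0$.

Let $K$ be a small closed box centered at $y$. By (C), the left side of
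\eqref{flux} is zero.

Suppose that $\alpha_+\ne\alpha_-$. Then $w^+-w^-$ is strictly monotone in $z$ on
$K$. For $x'$ in a small ball it changes sign at a point $z=\xi(x')$ close to
$z_0$. The function $w$ equals $w^+$ on one side of this point and $w^-$ on the
other. Thus, for small $h>0$,
\[
 |w^h_z-w_z|\geqslant\tfrac12|\alpha_+-\alpha_-|
 \qquad\text{a.e. in }\{\xi(x')<z<\xi(x')+h\}.
\]
Since $Dw$ is locally bounded, this gives $\int_K\DD(Dw^h,Dw)\dd\geqslant ch$, a
contradiction.

Therefore $\alpha_+=\alpha_->0$, and $w^h-w\geqslant\alpha_-h/2$ on $K$. Now
\eqref{flux} gives $\nu(K)=0$. So $w$ solves the equation near $y$, and it is
$C^1$ there. Both $u^+$ and $u^-$ touch $w$ from above at $y$. Hence
$Du^+(y)=Du^-(y)$, which is \eqref{reflect}.
\end{proof}

\subsection{Rigidity}

\begin{proposition}\label{prop:rigid}
Let $u$ be a positive solution of \eqref{eq} that satisfies {\rm(C)}.
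\begin{enumerate}
\item[\rm(a)] If $f\geqslant0$ and $\inf u=0$, then $u$ is radial and
nonincreasing about some point.
\item[\rm(b)] If $m=2$, $f$ is locally Lipschitz, and $u\to0$ at infinity, then
$u$ is radial about some point.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases $u$ is nonconstant and has infimum zero on every half-space. In
case (a) this follows from \eqref{weakH}.

\medskip
\noindent\textit{Regular level sets are spheres.}
Let $Du(x_0)\ne0$, $s=u(x_0)$, and $N=Du(x_0)/|Du(x_0)|$. On the open hemisphere
$S=\{\omega:\omega\cdot N>0\}$ define
\[
 \ell(\omega)=\inf\{t>0:u(x_0+t\omega)=s\}\in(0,\infty].
\]
The set $S'=\{\ell<\infty\}$ is nonempty, since otherwise $u>s$ on a half-space.
For $\omega\in S'$, Proposition~\ref{prop:reflect} shows that the ray crosses the
level $s$ transversally at $t=\ell(\omega)$. By the implicit function theorem,
$S'$ is open and $\ell$ is $C^1$ on it. Differentiate $u(x_0+\ell\omega)=s$ along
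a curve in $S'$ and use \eqref{reflect}:
\[
 0=\bigl(N-2(\omega\cdot N)\omega\bigr)\cdot(\dot\ell\omega+\ell\dot\omega)
 =\ell\,\dot\omega\cdot N-\dot\ell\,\omega\cdot N.
\]
So $\ell/(\omega\cdot N)$ is locally constant on $S'$. Let $2\rho$ be one of its
values. The set where this value is taken is open. It is also closed in $S$,
because a limit point $\omega$ satisfies $u(x_0+2\rho(\omega\cdot N)\omega)=s$
and hence lies in $S'$. Thus $\ell=2\rho\,\omega\cdot N$ on all of $S$.

With $x_1=x_0+\rho N$, this says that $u>s$ in $B_\rho(x_1)$ and $u=s$ on its
boundary. By \eqref{reflect}, $|Du|=|Du(x_0)|$ on that sphere. In particular, the
sphere is the component of $\{u=s\}$ through $x_0$.

\medskip
\noindent\textit{Nearby spheres are concentric.}
Near $\partial B_\rho(x_1)$, each level set is a connected radial graph of
regular points. By the previous step, $|Du|$ is constant on it. So $|Du|=g(u)$
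there, with $g$ continuous and positive. The $C^1$ function
$d=\int_s^u dt/g(t)$ vanishes on the sphere and satisfies $|Dd|=1$. Integration
along radial segments and along integral curves of $Dd$ shows that $|d|$ is the
distance to the sphere. Hence $u=U(|x-x_1|)$ with $U'<0$ in an annulus.

\medskip
\noindent\textit{Continuation.}
In case (b), the difference between $u$ and any of its images under an
orthogonal map fixing $x_1$ vanishes in an annulus. It solves a linear equation
$\Delta\phi+c(x)\phi=0$ with bounded $c$. By unique continuation~\cite{Aronszajn}
it vanishes identically.

In case (a), let $(r_1,r_2)\ni\rho$ be the maximal interval on which
$u=U(|x-x_1|)$ with $U'<0$. At a finite positive endpoint we must have $U'=0$,
since otherwise the two previous steps extend the interval. As
$r^{n-1}|U'|^{m-1}$ is nondecreasing, $r_2=\infty$. If $r_1>0$, then $U'(r_1)=0$
gives $\int_{B_{r_1}(x_1)}f(u)\dd=0$. Thus $u$ is $m$-harmonic in this ball with
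constant boundary values, and it is constant there.
\end{proof}

\section{Proof of Theorem \ref{thm:sym}}\label{sec:sym}

By Proposition~\ref{prop:rigid}, it suffices to verify (C). Since $f\geqslant0$,
we have $F_-=0$.

\subsection{Cutting along spheres}

\begin{proof}[Proof of {\rm(iv)} and {\rm(ii)}]
By Lemma~\ref{lem:super} and (iv),
\begin{equation}\label{sublinear}
 \frac1R\int_{B_{2R}\setminus B_R}|Du|^m\dd\longrightarrow0
\end{equation}
along a sequence $R\to\infty$. Given $\Pi$, fix $x_0\in\Pi$. Let $\chi$ be radial
about $x_0$ and decrease linearly from one to zero for
$\frac43R\leqslant|x-x_0|\leqslant\frac53R$. Then \eqref{sublinear} gives (C).
Case (ii) is contained in (iv), because $\inf_{B_R}u\to0$.
\end{proof}

\begin{proof}[Proof of {\rm(i)}]
Place the origin on $\Pi$, and let $\ell_R=\inf_{B_R}u$ and $v=\min\{u,1\}$. By
Lemma~\ref{lem:super}, there is $r\in(R,2R)$ with
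\[
 \int_{\partial B_r}|Dv|^m\,dS\leqslant CR^{n-1-m}\ell_R^{m-1}.
\]
Since $m>n-1$, Morrey's inequality on $\partial B_r$ bounds the oscillation of
$v$ there by $C\ell_R^{(m-1)/m}$. Also $\min_{\partial B_r}u\leqslant\ell_R\to0$.
For large $R$ we thus have $u<1$ on $\partial B_r$, and therefore
$\int_{\partial B_r}|Du|^m\,dS\to0$. Radial cutoffs whose gradient is supported
in a thin shell around $\partial B_r$ give (C).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ground}]
Suppose that $f\geqslant0$ near zero. Outside a compact set, $F_-(u)=0$ and $u$
is superharmonic. Cover $B_{2R}\setminus B_R$ by a bounded number of balls of
radius $R/20$. Since $n=3$ and $u\to0$, Lemma~\ref{lem:super} gives
\eqref{sublinear}. So (C) holds, and Proposition~\ref{prop:rigid}(b) applies.

Now let $f$ be analytic. The decay of $u$ forces $f(0)=0$. Hence either
$f\geqslant0$ near zero, or $f'(s)<0$ for small $s>0$. The second case is covered
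by the theorem of Li and Ni~\cite{LiNi}: positive solutions tending to zero are
radial if $f'(s)\leqslant0$ for small $s>0$.
\end{proof}

\subsection{Cutting along graphs}

In case (iii) the energy in $B_R$ may be of order exactly $R$. The part that
comes from $\{u<\varepsilon\}$ is at most $C\varepsilon R$. We construct a graph
that avoids almost all of the rest.

\begin{proof}[Proof of {\rm(iii)}]
Suppose that $u$ is not radial. We obtain a contradiction by verifying (C).

\medskip
\noindent\textit{A sequence of scales.}
By (iv), $\inf_{B_R}u\geqslant c(1+R)^{-\kappa_1}$. Then \eqref{inradius} gives
$\tau(s)\geqslant cs^{-1/\kappa_1}$ for small $s$. By the hypothesis on $F$ and
\eqref{exponents}, the reverse inequality holds along a sequence
$s_j\downarrow0$. With $\tau_j=\tau(s_j)$, we thus have
\begin{equation}\label{scales}
 s_j\asymp\tau_j^{-\kappa_1},\qquad s_j^{m-1}\tau_j^{n-m}\asymp\tau_j.
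\end{equation}
Choose $s_j'$ with $F(s_j')=\frac12F(s_j)$, and pass to a subsequence so that
$s_{j+1}<s_j'$. Let $\mu=f(u)\dd$. By \eqref{inradius} and
Lemma~\ref{lem:super}, for all $a,k>0$ and $y\in\R^n$,
\begin{equation}\label{linear}
 \mu(B_{a\tau_j}(y))\leqslant C_a\tau_j,\qquad
 \int_{B_{a\tau_j}(y)\cap\{u<k\}}|Du|^m\dd\leqslant C_ak\tau_j.
\end{equation}

Fix $\Pi=\{z=0\}$ and $\varepsilon>0$. Put $A=20n$ and
$Z=\{u\geqslant\varepsilon\}$. Below, $C$ may depend on $u$ and $f$, but not on
$\varepsilon$, $j$ or $R$.

\medskip
\noindent\textit{Covering the set $Z$.}
By \eqref{inradius}, every point of $Z$ lies within a fixed distance of a point
where $u\leqslant\varepsilon/2$. Since $Du$ is bounded, the Poincar\'e inequality
provides $\rho,c_\varepsilon>0$, depending on $\varepsilon$, such that
\[
 \int_{B_\rho(x)}|Du|^m\geqslant c_\varepsilon\qquad(x\in Z).
\]
Let $\delta=c_\varepsilon/(48\rho)$. For $t\geqslant\rho$, call $y\in t\Z^n$
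\emph{heavy} if
\[
 \int_{B_{2At}(y)}|Du|^m\dd>\delta t.
\]
If $y$ is not heavy, consider a maximal family of disjoint balls of radius $\rho$
centered in $Z\cap B_{At}(y)$. It shows that
\begin{equation}\label{cover}
 Z\cap B_{At}(y)\text{ is covered by at most }\frac t{48\rho}
 \text{ balls of radius }2\rho.
\end{equation}

\medskip
\noindent\textit{A scale with few heavy points.}
If $y$ is heavy, Lemma~\ref{lem:super} and the boundedness of $u$ give
\[
 \inf_{B_{2At}(y)}u\geqslant c\,\delta^{1/(m-1)}t^{-\kappa_1}.
\]
By \eqref{scales}, we can fix $\theta=\theta(\varepsilon)\in(0,1)$ such that the
right side is at least $s_j$ when $t=\theta\tau_j$. For this $t$ and every heavy
$y$, Lemma~\ref{lem:mass} yields
\[
 \mu\bigl(B_{8C_1\tau_j}(y)\cap\{s_j'<u<s_j\}\bigr)\geqslant c(\theta)\tau_j.
\]
These balls overlap at most $C\theta^{-n}$ times, and the intervals $(s_j',s_j)$
are disjoint.

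Let $\mathcal J$ be a finite set of indices with $\theta\tau_j\geqslant\rho$. Let
$R=\tau_l$, where $l$ is so large that $R$ is much larger than every $\tau_j$,
$j\in\mathcal J$. Denote by $N_j$ the number of heavy points in $B_{3R}$ for
$t=\theta\tau_j$. By \eqref{linear},
\[
 \sum_{j\in\mathcal J}\tau_jN_j\leqslant C(\theta)\mu(B_{4R})
 \leqslant C'(\theta)R.
\]
We take $\mathcal J$ with at least $C'(\theta)/\varepsilon$ elements. Then some
$j\in\mathcal J$ satisfies
\begin{equation}\label{few}
 \tau_jN_j\leqslant\varepsilon R.
\end{equation}
Fix this $j$, and let $t=\theta\tau_j$.

\medskip
\noindent\textit{The graphs.}
Let $k$ be an integer with $R\leqslant kt\leqslant2R$. For each $i\in\Z^{n-1}$ we
shall choose a height $h_i$ in the interval $H_i=[(k-|i|)t,(k-|i|+1)t]$, and set
\[
 \psi_k(x')=\max_i\bigl(h_i-2|x'-ti|\bigr).
\]
The $i$-th term is at most $kt+t-|x'|-|x'-ti|$. The term of the lattice point
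nearest to $x'$ is at least $kt-|x'|-3nt$. Hence $\psi_k$ is $2$-Lipschitz,
\begin{equation}\label{cone}
 \bigl|\psi_k(x')-(kt-|x'|)\bigr|\leqslant3nt,
\end{equation}
and the maximum is attained at an index with $|x'-ti|\leqslant4nt$. So the graph
of $\psi_k$ is covered by the patches $\Sigma_i(h_i)$, where
\[
 \Sigma_i(h)=\{(x',h-2|x'-ti|):|x'-ti|\leqslant4nt\}.
\]
For $h\in H_i$, this patch lies in $B_{At}(y)$, where
$y=t(i,k-\lfloor|i|\rfloor)$. The map $(k,i)\mapsto y$ is injective. Let $\bar y$
be the mirror image of $y$ in $\Pi$, and define
\[
 e(x',z)=|Du|^m(x',z)+|Du|^m(x',-z),\qquad
 \mathcal E_i(h)=\int_{\Sigma_i(h)}e\,dx'.
\]

If $y$ or $\bar y$ is heavy, Fubini's theorem and \eqref{linear} allow us to
choose $h_i\in H_i$ with
\[
 \mathcal E_i(h_i)\leqslant C\tau_j/t.
\]
Suppose that neither is heavy. The function $z+2|x'-ti|$ is $3$-Lipschitz, so a
ball of radius $2\rho$ meets $\Sigma_i(h)$ only for $h$ in an interval of length
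$12\rho$. By \eqref{cover}, both $\Sigma_i(h)$ and its mirror image avoid $Z$ for
a set of $h\in H_i$ of measure at least $t/2$. Among these we choose $h_i$ with
\[
 \mathcal E_i(h_i)\leqslant\frac2t\left(
 \int_{B_{At}(y)\setminus Z}|Du|^m\dd
 +\int_{B_{At}(\bar y)\setminus Z}|Du|^m\dd\right).
\]

By \eqref{cone}, the balls that occur above $\{\psi_k>0\}$ lie in $B_{3R}$. They
have bounded overlap. Summing over $i$ and $k$, and using \eqref{linear} and
\eqref{few}, we obtain
\[
 \sum_k\int_{\{\psi_k>0\}}e(x',\psi_k(x'))\,dx'
 \leqslant\frac Ct\left(\int_{B_{3R}\setminus Z}|Du|^m\dd+\tau_jN_j\right)
 \leqslant\frac{C\varepsilon R}t.
\]
There are at least $R/(2t)$ values of $k$. Fix one whose term is at most
$C\varepsilon$.

\medskip
\noindent\textit{The cutoff.}
For small $\lambda>0$, the function
\[
 \chi_\lambda=\min\bigl\{1,(\psi_k(x')-|z|)_+/\lambda\bigr\}
\]
is a cutoff for $\Pi$ and equals one on $B_{R/2}$. Since $e$ is continuous,
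\[
 \limsup_{\lambda\downarrow0}\int_{\R^n}|Du|^m|D\chi_\lambda|\dd
 \leqslant3\int_{\{\psi_k>0\}}e(x',\psi_k(x'))\,dx'\leqslant C\varepsilon.
\]
Here $R$ is arbitrarily large and $\varepsilon$ is arbitrarily small. This proves
(C) and completes the proof of Theorem~\ref{thm:sym}.
\end{proof}

\section{Proof of Theorem \ref{thm:liouville}}\label{sec:liouville}

In this section $f>0$ on $(0,\infty)$.

\subsection{The radial equation}

For $a>0$, let $U_a$ be the decreasing solution of
\[
 \Phi:=r^{n-1}|U'|^{m-1}=\int_0^rt^{n-1}f(U)\,dt,\qquad U(0)=a,
\]
considered as long as it is positive. It exists by Schauder's theorem.

We check uniqueness, since $f$ is only continuous. Where $U'<0$, take $t=a-U$ as
the independent variable. Then $\xi=\log r$ and $\eta=\log|U'|$ satisfy
\begin{equation}\label{hodograph}
 \dot\xi=e^{-\xi-\eta},\qquad
 (m-1)\dot\eta=f(a-t)e^{-m\eta}-(n-1)e^{-\xi-\eta}.
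\end{equation}
This system is locally Lipschitz in $(\xi,\eta)$, which gives uniqueness away
from the origin. As $t\downarrow0$, every solution with $U(0)=a$ satisfies
\[
 te^{-\xi-\eta}\to\frac{m-1}m,\qquad tf(a-t)e^{-m\eta}\to\frac{n(m-1)}m.
\]
So the difference $X$ of two such solutions of \eqref{hodograph} tends to zero,
and
\[
 t\dot X=(M+o(1))X,\qquad
 M=\frac1m\begin{pmatrix}1-m&1-m\\ n-1&n-1-mn\end{pmatrix}.
\]
The matrix $M$ has negative trace and positive determinant. Hence a suitable
positive definite quadratic form of $X$ is nonincreasing for small $t$, and
$X=0$. By uniqueness and the Arzel\`a--Ascoli theorem, $U_a$ depends continuously
on $a$, in $C^1$ on compact intervals of positivity.

For a decreasing radial solution define $b=U-r|U'|/\kappa$. Direct
differentiation gives
\begin{gather}
 b'=-\frac{r f(U)|U'|^{2-m}}{n-m}<0,\label{bprime}\\
 \Bigl(r^nF(U)-\frac{n-m}m\Phi b\Bigr)'
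 =\frac{n-m}m\,r^{n-1}\bigl(m^*F(U)-Uf(U)\bigr).\label{pohozaev}
\end{gather}
The second formula is the Pohozaev identity. As in \eqref{radial},
$b\geqslant0$ for any solution that remains positive up to infinity.

\subsection{Existence of a radial solution}

\begin{proposition}\label{prop:exist}
If $F(s)=o(s^{m^*})$ as $s\downarrow0$, then for every $a_0>0$ there is
$a\in(0,a_0]$ such that $U_a$ is positive on $[0,\infty)$.
\end{proposition}

\begin{proof}
Suppose that each $U_a$, $a\in(0,a_0]$, reaches zero at a finite radius. It does
so with nonzero slope. Hence there is a radius $r^*(a)$ at which $U_a>0$ and
$b<0$. Fix $0<\delta<U_{a_0}(r^*(a_0))$.

\medskip
\noindent\textit{A solution in an exterior domain.}
We use the zero-mass variational problem of Berestycki and Lions~\cite{BL}, with
an upper obstacle. Let $G(s)=F(\min\{s_+,\delta\})$ and
\[
 S=\sup\Bigl\{\int G(v)\dd:\ v\in D^{1,m}(\R^n),\ \|Dv\|_m\leqslant1\Bigr\}.
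\]
Then $0<S<\infty$ by the Sobolev inequality. After truncation and Schwarz
symmetrization, a maximizing sequence consists of radial nonincreasing functions
with
\begin{equation}\label{Wdecay}
 0\leqslant v(r)\leqslant\min\{\delta,Cr^{-(n-m)/m}\}.
\end{equation}
Since $G(s)=o(s^{m^*})$, the integrals of $G(v)$ outside large balls are
uniformly small. So a maximizer $v$ exists and satisfies \eqref{Wdecay}.

By dilation, $\int G(\phi)\dd\leqslant S\|D\phi\|_m^{m^*}$ for all
$\phi\in D^{1,m}$, with equality at $v$, and $\|Dv\|_m=1$. Take
$\phi=v\pm t\varphi$ with $0\leqslant\varphi\in C_c^\infty$ and let
$t\downarrow0$. Since $f(0)=0$, this gives
\[
 f(v)\mathbf 1_{\{v<\delta\}}\leqslant-m^*S\,\Lapm v\leqslant f(v).
\]
Hence $v$ is positive and $C^1$, and a dilate $W$ of $v$ solves \eqref{eq} on
$\{W<\delta\}$. If $\{W=\delta\}$ contained at most one point, $W$ would be a
positive radial solution with $W(0)<a_0$. So this set is a closed ball of some
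radius $\rho>0$. We have
\[
 W(\rho)=\delta,\qquad W'(\rho)=0,\qquad 0<W\leqslant Cr^{-(n-m)/m},\qquad
 r|W'|\leqslant\kappa W.
\]

\medskip
\noindent\textit{Upward crossings.}
Let $I$ be the set of $a\in(0,a_0]$ such that
\[
 U_a(r)=W(r)\quad\text{and}\quad U_a'(r)>W'(r)\qquad\text{for some }r>\rho.
\]
This set is relatively open. At such a crossing, $r|U_a'|<\kappa U_a$, so the
function $b$ of $U_a$ is positive there. For $a=a_0$, \eqref{bprime} would give
$r<r^*(a_0)$ and hence $U_{a_0}(r)>\delta$. So $a_0\notin I$.

The set $I$ is also relatively closed. Let $I\ni a_j\to a\in(0,a_0]$, with
crossing radii $r_j$. For large $j$, the function $b$ of $U_{a_j}$ is negative at
$r^*(a)$, so $r_j<r^*(a)$. At a limit point $r\geqslant\rho$ we have
$U_a(r)=W(r)$ and $0>U_a'(r)\geqslant W'(r)$. In particular $r\ne\rho$. If the
derivatives were equal, uniqueness for \eqref{hodograph} would give $U_a=W>0$ on
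$[r,\infty)$. Thus $a\in I$. By connectedness, $I$ is empty.

\medskip
\noindent\textit{Small initial values.}
The function $\frac{m-1}m|U_a'|^m+F(U_a)$ is nonincreasing. Therefore
$|U_a'|\leqslant CF(a)^{1/m}$, and $U_a(r_a)\geqslant a/2$ at $r_a=c\tau(a)$. By
the hypothesis on $F$,
\[
 a\,r_a^{(n-m)/m}=c'\bigl(a^{m^*}/F(a)\bigr)^{(n-m)/m^2}\longrightarrow\infty
 \qquad(a\downarrow0).
\]
For small $a$ it follows that $r_a>\rho$ and $U_a(r_a)>W(r_a)$, whereas
$U_a(\rho)<W(\rho)$. At the first intersection after $\rho$ we have
$U_a'\geqslant W'$, and equality is excluded as before. Hence $a\in I$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}{\rm(i)}]
A positive radial solution is decreasing, hence bounded. Conversely, let $u$ be a
bounded positive solution. Then $\inf u=0$ by Lemma~\ref{lem:radial}. If $u$ is
radial, there is nothing to prove. Otherwise Theorem~\ref{thm:sym} gives $n>m+1$
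and $F(s)=o(s^\beta)$. Since $n\leqslant2m$, we have $\beta\geqslant m^*$ by
\eqref{exponents}, and Proposition~\ref{prop:exist} applies.
\end{proof}

\subsection{Optimality}\label{sec:examples}

Let $n>m+1$. Let $g>0$ be continuous on $[0,\infty)$, tend to zero at infinity,
and satisfy $\int_0^\infty t^{n-2}g\,dt<\infty$. Define a decreasing function $V$
by
\begin{equation}\label{cylinder}
 r^{n-2}|V'|^{m-1}=\int_0^rt^{n-2}g(t)\,dt,\qquad V(\infty)=0.
\end{equation}
If $f$ is any continuous function with $f(V(r))=g(r)$, then $u(x',z)=V(|x'|)$ is
a bounded positive solution of \eqref{eq} that is not radial. Here
$V\asymp r^{-\kappa_1}$ at infinity, so the expression in
Theorem~\ref{thm:sym}(iv) stays between two positive constants. For
$g=(1+r)^{1-n}\log^{-2}(2+r)$ we obtain $F(s)\asymp s^\beta\log^{-2}(1/s)$ near
zero. Thus the dimension $m+1$ and both exponents in Theorem~\ref{thm:sym} are
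optimal.

\begin{proof}[Proof of Theorem~\ref{thm:liouville}{\rm(ii)}]
Since $n>2m$, we can fix exponents with
\[
 \beta-1<q_0<q_1<m^*-1<p:=\frac{(n-1)m}{n-1-m}-1.
\]

\medskip
\noindent\textit{The nonlinearity.}
For a suitable $c_0>0$, the Aubin--Talenti functions
\[
 V_\lambda(r)=c_0\left(\frac\lambda{1+(\lambda r)^{m/(m-1)}}\right)^{(n-1-m)/m}
\]
solve $-\Lapm V_\lambda=V_\lambda^p$ in $\R^{n-1}$. For large $\lambda$, define
$\rho$ by $V_\lambda(\rho)=1$. As $\lambda\to\infty$, we have $\rho\to0$ and
$\rho|V_\lambda'(\rho)|\to\kappa_1$. Fix $\Lambda>1$, and set
\[
 g=V_\lambda^p\quad\text{on }[0,\rho],\qquad
 g(r)=\min\{1,(\Lambda\rho/r)^{\kappa_1q_0}\}\quad\text{on }[\rho,\infty).
\]
By \eqref{exponents}, $\kappa_1q_0>n-1$. Let $V$ be given by \eqref{cylinder}.
For $r\geqslant\rho$, the integral in \eqref{cylinder} equals
\[
 \bigl(\kappa_1^{m-1}+o(1)\bigr)\rho^{n-1-m}+O\bigl((\Lambda\rho)^{n-1}\bigr).
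\]
Hence, uniformly for $r\geqslant\rho$ as $\lambda\to\infty$,
\begin{equation}\label{tail}
 V(r)=(1+o(1))(\rho/r)^{\kappa_1},\qquad r|V'(r)|=(\kappa_1+o(1))V(r).
\end{equation}
On $[0,\rho]$ we have $V=V_\lambda+d$, where $d=V(\rho)-1=o(1)$. Define $f(0)=0$,
\[
 f(V(r))=g(r)\quad(r\geqslant\rho),\qquad f(s)=(s-d)^p\quad(s\geqslant1+d).
\]
This function is continuous and nondecreasing, and it is positive and locally
Lipschitz on $(0,\infty)$. The function $V(|x'|)$ is a bounded positive solution
of \eqref{eq}.

Let $s_0=V(\Lambda\rho)$. Then $f=1$ on $[s_0,1+d]$. For large $\lambda$,
\eqref{tail} gives
\begin{equation}\label{subcritical}
 s_0\leqslant2\Lambda^{-\kappa_1},\qquad
 s^{-q_1}f(s)\text{ is nonincreasing on }(0,1+d].
\end{equation}

Suppose that $U$ is a positive radial solution in $\R^n$. It decreases to zero,
and $b\geqslant0$. Since $f$ is nondecreasing,
\begin{equation}\label{slopes}
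 \frac rn f(U)\leqslant|U'|^{m-1}\leqslant\Bigl(\frac{\kappa U}r\Bigr)^{m-1}.
\end{equation}

\medskip
\noindent\textit{The case $U(0)\leqslant1+d$.}
By \eqref{subcritical}, $Uf(U)\leqslant(q_1+1)F(U)<m^*F(U)$. So the expression
differentiated in \eqref{pohozaev} increases strictly from zero. By
\eqref{slopes}, it is at most $r^nUf(U)\leqslant Cr^{n-m}U^m$. On the other hand,
$f(U)\geqslant cU^{q_1}$, and \eqref{slopes} gives
$U\leqslant Cr^{-m/(q_1-m+1)}$. As $q_1<m^*-1$, it follows that
$r^{n-m}U^m\to0$. This is a contradiction.

\medskip
\noindent\textit{The case $U(0)>1+d$.}
Let $U(r_1)=1+d$ and $U(r_2)=s_0$. On $[0,r_1]$, the function $U-d\geqslant1$
solves the equation with nonlinearity $s^p$. For this function,
\eqref{pohozaev} gives
\[
 \Phi(r_1)\bigl(b(r_1)-d\bigr)\geqslant c_1\int_0^{r_1}r^{n-1}(U-d)^{p+1}dr
 \geqslant c_1\Phi(r_1),\qquad c_1=1-\frac{m^*}{p+1}>0.
\]
Thus $b(r_1)\geqslant c_1+d$. On $[r_1,r_2]$ we have $f(U)=1$ and $U\leqslant2$.
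By \eqref{slopes} and \eqref{bprime},
\[
 r_2^m\leqslant n(\kappa s_0)^{m-1},\qquad
 |b'|\leqslant C(n,m)\bigl(r^{m-1}+r^{1/(m-1)}\bigr)\quad\text{on }[r_1,r_2].
\]
For small $s_0$ we conclude that
\[
 c_1+d-C(n,m)s_0^{(m-1)/m}\leqslant b(r_2)\leqslant s_0.
\]
This is impossible if we first take $\Lambda$ large and then take $\lambda$
large. For such a choice, \eqref{eq} has no positive radial solution.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Aronszajn} N.~Aronszajn, \emph{A unique continuation theorem for
solutions of elliptic partial differential equations or inequalities of second
order}, J. Math. Pures Appl. \textbf{36} (1957), 235--249.

\bibitem{BFP} R.~Bam\'on, I.~Flores and M.~del Pino, \emph{Ground states of
semilinear elliptic equations: a geometric approach}, Ann. Inst. H. Poincar\'e
Anal. Non Lin\'eaire \textbf{17} (2000), 551--581.

\bibitem{BL} H.~Berestycki and P.-L.~Lions, \emph{Nonlinear scalar field
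equations, I. Existence of a ground state}, Arch. Rational Mech. Anal.
\textbf{82} (1983), 313--345.

\bibitem{BGHV} M.-F.~Bidaut-V\'eron, M.~Garc\'ia-Huidobro and L.~V\'eron,
\emph{Estimates of solutions of elliptic equations with a source reaction term
involving the product of the function and its gradient}, Duke Math. J.
\textbf{168} (2019), 1487--1537.

\bibitem{Brock} F.~Brock, \emph{Continuous rearrangement and symmetry of
solutions of elliptic problems}, Proc. Indian Acad. Sci. Math. Sci.
\textbf{110} (2000), 157--204.

\bibitem{CGS} L.~A.~Caffarelli, B.~Gidas and J.~Spruck, \emph{Asymptotic symmetry
and local behavior of semilinear elliptic equations with critical Sobolev
growth}, Comm. Pure Appl. Math. \textbf{42} (1989), 271--297.

\bibitem{DiB} E.~DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak
solutions of degenerate elliptic equations}, Nonlinear Anal. \textbf{7} (1983),
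827--850.

\bibitem{GNN} B.~Gidas, W.-M.~Ni and L.~Nirenberg, \emph{Symmetry of positive
solutions of nonlinear elliptic equations in $\R^n$}, Adv. Math. Suppl. Stud.
\textbf{7A}, Academic Press, 1981, 369--402.

\bibitem{GS} B.~Gidas and J.~Spruck, \emph{Global and local behavior of positive
solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. \textbf{34}
(1981), 525--598.

\bibitem{HKM} J.~Heinonen, T.~Kilpel\"ainen and O.~Martio, \emph{Nonlinear
Potential Theory of Degenerate Elliptic Equations}, Dover, 2006.

\bibitem{LiNi} Y.~Li and W.-M.~Ni, \emph{Radial symmetry of positive solutions of
nonlinear elliptic equations in $\R^n$}, Comm. Partial Differential Equations
\textbf{18} (1993), 1043--1054.

\bibitem{LZ} Y.~Y.~Li and L.~Zhang, \emph{Liouville-type theorems and
Harnack-type inequalities for semilinear elliptic equations}, J. Anal. Math.
\textbf{90} (2003), 27--87.

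\bibitem{LinNi} C.-S.~Lin and W.-M.~Ni, \emph{A counterexample to the nodal
domain conjecture and a related semilinear equation}, Proc. Amer. Math. Soc.
\textbf{102} (1988), 271--277.

\bibitem{OpenAI} OpenAI, \emph{The subcritical H\'enon--Lane--Emden conjecture},
preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{PQS} P.~Pol\'a\v cik, P.~Quittner and Ph.~Souplet, \emph{Singularity and
decay estimates in superlinear problems via Liouville-type theorems, I}, Duke
Math. J. \textbf{139} (2007), 555--579.

\bibitem{QS} P.~Quittner and Ph.~Souplet, \emph{Liouville theorems and universal
estimates for superlinear elliptic problems without scale invariance},
arXiv:2407.04154.

\bibitem{SZ1999} J.~Serrin and H.~Zou, \emph{Symmetry of ground states of
quasilinear elliptic equations}, Arch. Ration. Mech. Anal. \textbf{148} (1999),
265--290.

\bibitem{SZ2002} J.~Serrin and H.~Zou, \emph{Cauchy--Liouville and universal
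boundedness theorems for quasilinear elliptic equations and inequalities}, Acta
Math. \textbf{189} (2002), 79--142.

\bibitem{Dich} \emph{Sharp Liouville dichotomy and rigidity at the Sobolev
critical threshold}, preprint, arXiv:2612.10688.

\bibitem{Tolksdorf} P.~Tolksdorf, \emph{Regularity for a more general class of
quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984),
126--150.

\bibitem{Trudinger} N.~S.~Trudinger, \emph{On Harnack type inequalities and their
application to quasilinear elliptic equations}, Comm. Pure Appl. Math.
\textbf{20} (1967), 721--747.

\bibitem{WYZ1} T.~Wu, J.~Yan and H.~Zhu, \emph{The $m$-Laplace equation with a
gradient term I: Liouville theorem in the second subcritical case},
arXiv:2609.30006.

\bibitem{WYZ2} T.~Wu, J.~Yan and H.~Zhu, \emph{The $m$-Laplace equation with a
gradient term II: classification in the second critical case},
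arXiv:2609.33583.

\bibitem{Zhang} Y.~R.-Y.~Zhang, \emph{Critical $p$-Laplace equations with
monotone coefficients: Liouville classification and a Schoen-type Harnack
inequality}, arXiv:2608.09113.

\bibitem{Zou} H.~Zou, \emph{Symmetry of positive solutions of $\Delta u+u^p=0$ in
$\R^n$}, J. Differential Equations \textbf{120} (1995), 46--88.

\end{thebibliography}

\end{document}
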